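\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\DDD}{\mathcal{D}}
\newcommand{\FFF}{\mathcal{F}}
\newcommand{\GGG}{\mathcal{G}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\VVV}{\mathcal{V}}
\newcommand{\WWW}{\mathcal{W}}
\newcommand{\Lag}{\mathsf{L}}
\newcommand{\Mar}{\mathsf{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ulim}{\varlimsup}
\DeclareMathOperator{\lag}{lag}
\DeclareMathOperator{\mar}{mar}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
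\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Markov and Lagrange spectra beyond the modular surface]
{Markov and Lagrange spectra beyond the modular surface: imaginary
quadratic fields, cusped manifolds, and H\"older continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every cusped hyperbolic orbifold of finite volume and dimension two or
three, we determine the Hausdorff dimension of the part of the Markov and
Lagrange spectra below a given level, and prove that it depends continuously
on the level. In particular, Moreira's theorem on the classical spectra holds
for the approximation of complex numbers by elements of any imaginary
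quadratic field. We also show that the dimension is locally H\"older
continuous wherever it is positive, which strengthens Moreira's theorem in the
classical case. In place of continued fractions, the proof uses a
decomposition of geodesic segments in the manner of Climenhaga and Thompson.
The entropy gap for this decomposition comes from a bound on unit distances in
the plane.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the fractal geometry of Diophantine approximation
constants. For an irrational number $x$, put
\begin{equation}\label{eqn:lag}
\lag(x)=\ulim_{|q|\to\infty}\frac{1}{|q|\,|qx-p|},
\end{equation}
where $p$ and $q$ range over $\ZZ$. The finite values of $\lag$ form the
\emph{Lagrange spectrum} $\Lag$. The \emph{Markov spectrum} $\Mar$ is the set
of finite values of
\begin{equation}\label{eqn:mar}
\frac{\sqrt{|\operatorname{disc}Q|}}{\inf\{|Q(p,q)| : (p,q)\neq(0,0)\}},
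\end{equation}
where $Q$ ranges over the indefinite real binary quadratic forms. Both sets are
discrete below $3$, and both contain a half-line \cite{CF}. Moreira \cite{Mo}
described the transition between these regimes. He proved that
\begin{equation}\label{eqn:moreira}
\dim_H(\Lag\cap(0,t))=\dim_H(\Mar\cap(0,t))=\min\{1,2D(t)\},
\end{equation}
where $D(t)=\dim_H\{x:\lag(x)\le t\}$, that this is a continuous function of
$t$, and that it is positive exactly when $t>3$.

The same definitions make sense over an imaginary quadratic field $\KK$: let
$p,q$ range over the ring of integers $\OOO_\KK$, let $x\in\CC\setminus\KK$,
and let $Q$ be a non-degenerate complex form. We write $\Lag_\KK$, $\Mar_\KK$
and $D_\KK$ for the resulting objects. A.~L.~Schmidt \cite{Sc} found the
discrete part of the Gaussian spectrum, Maucourant \cite{Ma} proved that the
spectra are closed, and Parkkonen and Paulin \cite{PaPa} proved that they
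contain a half-line. To our knowledge, the following has not been settled for
any such field.

\begin{problem}
Does Moreira's theorem hold for approximation by elements of an imaginary
quadratic field?
\end{problem}

\begin{thma}\label{thm:complex}
For every imaginary quadratic field $\KK$ and every $t>0$,
\[
\dim_H(\Lag_\KK\cap(0,t))=\dim_H(\Mar_\KK\cap(0,t))=\min\{1,2D_\KK(t)\}.
\]
The function $D_\KK$ is continuous, and it is locally H\"older continuous on
the set where it is positive.
\end{thma}

The last assertion raises the question of regularity over $\mathbb{Q}$. The
function \eqref{eqn:moreira} is not H\"older continuous \cite{Mo}; indeed,
Erazo, Guti\'errez-Romo, Moreira and Roma\~na \cite{EGMR} showed that its
value at $3+\eps$ is asymptotic to $2\log|\log\eps|/|\log\eps|$. We prove that
$3$ is the only point where this failure occurs.

\begin{thma}\label{thm:classical}
For the classical spectra, $D(t)$ and $\dim_H(\Lag\cap(0,t))$ are locally
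H\"older continuous on $(3,\infty)$.
\end{thma}

Both theorems are cases of our main result (Theorem~\ref{thm:main}), which
applies to the heights of geodesics in any cusped hyperbolic orbifold of finite
volume and dimension $2$ or $3$. It needs no assumption of arithmeticity or
genericity.

We now compare this with earlier work. Moreira's proof uses continued
fractions, and in particular the order structure of the real line. It has been
extended to horseshoes of surface diffeomorphisms by Cerqueira, Matheus and
Moreira \cite{CMM}, and to geodesic flows on surfaces by Cerqueira, Moreira and
Roma\~na \cite{CMR}. Those results concern \emph{generic} systems and height
functions, so they do not apply to a given cusp, and their stable and unstable
Cantor sets lie in lines. Moreira and Zamudio \cite{MZ} proved a dimension
formula for products of Cantor sets in $\CC$. This is close to our
Proposition~\ref{prop:distance}, but it does not supply Cantor sets lying below
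a prescribed level, which is the main difficulty. For expanding circle maps
with a hole, the regularity of the dimension of the surviving set was studied
by Urba\'nski \cite{Ur} and by Carminati and Tiozzo \cite{CaTi}; there the
constraint involves only the future of an orbit.

The difficulty is that orbits below a given level cannot be glued freely. Two
geodesic segments that nearly meet are shadowed by a geodesic, but the
shadowing error can push it above the level. Our way around this is the idea of
Climenhaga and Thompson \cite{CT}: ask for gluing only on a collection $\GGG$ of
good segments, and show that the collection $\CCC$ of obstructions has less than
full entropy. Here a segment is good if its distance from the top level
dominates the shadowing error at every time. The obstructions are long segments
that come exponentially close to the top level at their midpoint.

To count the obstructions, we put the relevant cusp at $\infty$. The height of a
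geodesic is then half the Euclidean distance between its endpoints, so an
obstruction is a pair of endpoints at an almost prescribed distance. Two
circles meet in at most two points. The argument that Erd\H{o}s \cite{Er} used
to bound unit distances turns this into an entropy gap of a factor $11/12$. (See
\cite{OO} for unit distance bounds in fractal sets.)

Two features differ from \cite{CT}. We have no transitivity, so good segments
are glued only when their ends are close. Also, we use the gap to compare two
different levels rather than to construct a measure. Deleting the segments that
come within $\delta$ of the top level deletes only obstructions of length at
least about $\log(1/\delta)$, and this costs a power of $\delta$ in entropy. The
passage from this estimate to the spectra uses an excursion argument of Moreira
\cite{Mo} and the local entropy averages of Hochman and Shmerkin \cite{HS}.

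Section~\ref{sec:results} contains the definitions and the main result, and
\S\ref{sec:apps} derives Theorems~\ref{thm:complex} and~\ref{thm:classical}
from it. The main result is proved in \S\S\ref{sec:regularity}--\ref{sec:spectra},
apart from a proposition on distance sets whose proof occupies
\S\ref{sec:technical}.

\section{Definitions and statement of result}\label{sec:results}

\subsection{Heights and spectra}

Let $X$ be $\HH^2$ or $\HH^3$, in the upper half-space model with coordinates
$(z,y)$. We regard $\HH^2$ as a subset of $\HH^3$, so that boundary points lie
in $\CC\cup\{\infty\}$ and orientation-preserving isometries are M\"obius maps.
Geodesics have unit speed. Let $\Gamma$ be a non-cocompact lattice of
orientation-preserving isometries of $X$. Let $\HHH$ be a $\Gamma$-invariant
family of horoballs, one centred at each parabolic fixed point. The horoballs
may overlap.

For $H\in\HHH$, choose an orientation-preserving isometry $M_H$ of $X$ taking
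$H$ to $\{y\ge1\}$, and let $b_H=\log y\circ M_H$. The \emph{height} is
$b=\max_H b_H$. It is $\Gamma$-invariant, $1$-Lipschitz and bounded below, and
its sublevel sets are compact modulo $\Gamma$. Only finitely many $b_H$ exceed a
given number on a given compact set.

Let $c$ be the geodesic from $\xi$ to $\eta$. If neither endpoint is the centre
of $H$, then for some $s_0$,
\begin{equation}\label{eqn:peak}
b_H(c(s))=\log\bigl(\tfrac12|M_H\xi-M_H\eta|\bigr)-\log\cosh(s-s_0).
\end{equation}
Otherwise $b_H\circ c$ has constant slope $\pm1$. Define
\[
\mar(c)=2\exp\sup_s b(c(s))=\sup_H|M_H\xi-M_H\eta|,
\qquad
\lag(\eta)=2\exp\ulim_{s\to\infty}b(c(s)).
\]
The second quantity does not depend on $\xi$. The finite values of $\mar$ and
$\lag$ form the \emph{Markov spectrum} $\Mar$ and the \emph{Lagrange spectrum}
$\Lag$ of $(\Gamma,\HHH)$. We set
\[
D(t)=\dim_H\{\eta\in\partial X:\lag(\eta)\le t\},
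\]
with the convention that the empty set has dimension $0$.

\subsection{Languages for geodesics}

Fix a number $\tau_*$, as large as we please, and a closed ball $B$ with centre
$o$ such that $\Gamma B\supset\{b\le\tau_*\}$. All levels $\tau$ below are less
than $\tau_*$. The level $\tau$ corresponds to $t=2e^\tau$.

\begin{definition}
A \emph{$\tau$-segment} of length $n\in\{0,1,2,\dots\}$ is a geodesic
$c\colon[0,n]\to X$ with $b\circ c\le\tau$, together with \emph{marks}
$\gamma_0,\dots,\gamma_n\in\Gamma$ such that $c(j)\in\gamma_jB$. Its
\emph{label} is $\gamma_0^{-1}\gamma_n$, and its \emph{margin} is
$\min_s(\tau-b(c(s)))$.
\end{definition}

Subsegments with integer endpoints inherit marks, and the labels of consecutive
subsegments multiply. Labels will play the part of words. For a collection
$\DDD$ of segments, $\#\DDD_n$ denotes the number of distinct labels of its
members of length $n$. Let $\LLL(\tau)$ be the collection of all
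$\tau$-segments, and put $N_n(\tau)=\max\{1,\#\LLL(\tau)_n\}$. This sequence is
submultiplicative, so we may define
\[
h(\tau)=\lim_{n\to\infty}\frac1n\log N_n(\tau)=\inf_{n\ge1}\frac1n\log N_n(\tau).
\]
By compactness, $N_n(\tau+\eps)=N_n(\tau)$ for fixed $n$ and all small $\eps>0$.
Hence $h$ is non-decreasing and continuous from the right. It vanishes for
$\tau<\inf b$.

\subsection{Statement of results}

\begin{thma}\label{thm:main}
Let $\Gamma$ and $\HHH$ be as above.
\begin{enumerate}[\upshape(1)]
\item The function $D$ is continuous on $(0,\infty)$, and locally H\"older
continuous on $\{t:D(t)>0\}$. Moreover, $D(2e^\tau)=h(\tau)$.
\item For every $t>0$,
\[
\dim_H(\Lag\cap(0,t))=\dim_H(\Mar\cap(0,t))=\min\{1,2D(t)\}.
\]
\end{enumerate}
\end{thma}

The endpoints of rays that are bounded modulo $\Gamma$ form a set of full
dimension in $\partial X$ \cite{BJ}. Thus $\sup_tD(t)=\dim X-1$, and continuity
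gives the following.

\begin{corollary}
The function $t\mapsto\dim_H(\Lag\cap(0,t))$ takes every value in $[0,1]$.
\end{corollary}

\begin{remark}
We make no claim that our H\"older exponents are sharp, and we do not treat
$\dim X\ge4$. The incidence argument of Lemma~\ref{lem:high} cannot work
unchanged in all dimensions: in $\RR^4$ there are two circles such that every
point of one is at the same distance from every point of the other.
\end{remark}

Part (2) requires a statement about distance sets. A finite set $\WWW$ of at
least two M\"obius maps is a \emph{Schottky family} if there are disjoint closed
discs $\Delta^\pm$ in the Riemann sphere with the following property: for each
sign, the discs $g^{\pm1}(\Delta^\pm)$, $g\in\WWW$, are disjoint and lie in the
interior of $\Delta^\pm$. Let $K^\pm\subset\Delta^\pm$ be the Cantor set of
limits of $g_1^{\pm1}\cdots g_k^{\pm1}(\Delta^\pm)$ as $k\to\infty$, where
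$g_i\in\WWW$. Let $\mu^\pm$ be the law of this limit when the $g_i$ are
independent and uniformly distributed. The family \emph{has exponent $s$} if
both measures give mass $O(r^s)$ to every spherical ball of radius $r$.

\begin{proposition}\label{prop:distance}
Let $\WWW$ be a Schottky family with exponent $s>0$, and let $U^\pm\subset K^\pm$
be non-empty and relatively open. Let $M^\pm$ be M\"obius maps such that
$M^-U^-$ and $M^+U^+$ are disjoint subsets of $\CC$. Then
\[
\dim_H\{|M^-\xi-M^+\eta|:\xi\in U^-,\ \eta\in U^+\}\ge\min\{1,2s\}.
\]
\end{proposition}

\section{Application to Diophantine approximation}\label{sec:apps}

\subsection{Discrete sets of vectors}

Suppose that $\Gamma$ is the image of a subgroup of $SL_2(\RR)$ or $SL_2(\CC)$
preserving a closed discrete set $\VVV$ of non-zero vectors. Suppose also that
the ratios $p/q$, for $(p,q)\in\VVV$, are exactly the parabolic fixed points of
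$\Gamma$. For $v=(p,q)$ define
\[
e^{b_v(z,y)}=\frac{y}{|qz-p|^2+|q|^2y^2}.
\]
Then $\{b_v\ge0\}$ is a horoball centred at $p/q$, which depends equivariantly
on $v$. Let $\HHH$ consist of the largest of these horoballs at each point, so
that $b=\max_vb_v$.

Along the geodesic from $\xi$ to $\eta$, the maximum of $2e^{b_v}$ is
$|\xi-\eta|/(|q\xi-p|\,|q\eta-p|)$. Along the vertical geodesic ending at $\eta$
it is $1/(|q|\,|q\eta-p|)$, attained at $y=|\eta-p/q|$. It follows that $\mar$ is
given by \eqref{eqn:mar} for the form $Q(p,q)=(p-\xi q)(p-\eta q)$, and that
$\lag$ is given by \eqref{eqn:lag} at non-parabolic points, with $(p,q)$ ranging
over $\VVV$. At parabolic points $\lag$ is infinite.

\subsection{Number fields}

Let $\VVV=\OOO_\KK^2\setminus\{0\}$ and $\Gamma=PSL_2(\OOO_\KK)$. This is a
non-cocompact lattice acting on $\HH^3$, whose set of parabolic fixed points is
$\KK\cup\{\infty\}$, whatever the class number \cite{EGM}. Thus
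Theorem~\ref{thm:complex} follows from Theorem~\ref{thm:main}.

Taking $\VVV=\ZZ^2\setminus\{0\}$ and $\Gamma=PSL_2(\ZZ)$ acting on $\HH^2$ gives
the classical spectra. Since $D(t)>0$ for $t>3$ by \cite{Mo},
Theorem~\ref{thm:classical} follows as well.

\subsection{Veech surfaces}

The holonomy vectors of the saddle connections of a Veech surface form a set
$\VVV$ of the above kind for its Veech group \cite{Ve}. Theorem~\ref{thm:main}
therefore also applies to the Lagrange spectra of closed $SL_2(\RR)$-orbits of
translation surfaces, introduced by Hubert, Marchese and Ulcigrai \cite{HMU}.

\section{Proof of Theorem~\ref{thm:main}: regularity of the dimension}
\label{sec:regularity}

We write $C$ for positive constants whose value may change from line to line.
They never depend on the level $\tau$, on lengths of segments, or on the margin
$\delta$ introduced below.

\subsection{Upper bounds}

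\begin{lemma}\label{lem:upper}
Let $t=2e^\tau$. Then $D(t)\le h(\tau)$. Moreover, $\Lag\subset\Mar$ and
$\dim_H(\Mar\cap(0,t])\le2h(\tau)$.
\end{lemma}

\begin{proof}
Let $E_\tau$ be the set of endpoints of rays that start in $B$ and stay in
$\{b\le\tau\}$. The rays from $B$ that lie in a given ball $\gamma B$ at time $n$
end in a set of spherical diameter at most $Ce^{-n}$. So $E_\tau$ is covered by
$N_n(\tau)$ such sets, and its upper box dimension is at most $h(\tau)$. If
$\lag(\eta)\le t$, then $\eta\in\Gamma E_{\tau+\eps}$ for every small $\eps>0$.
The first claim follows by right continuity of $h$.

Now take a Markov or Lagrange value that is at most $t$. Choose times along the
corresponding geodesic at which $b$ approaches its supremum or upper limit,
translate these points into $B$, and pass to a limit. This gives a geodesic $c$
whose Markov value is the given number, and on which $b$ attains its maximum at a
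point of $B$. Its endpoints $\xi,\eta$ lie in $E_\tau$, and
$\mar(c)=|M_H\xi-M_H\eta|$ for one of finitely many horoballs $H$. Hence
$\Mar\cap(0,t]$ is covered by finitely many locally Lipschitz images of subsets
of $E_\tau\times E_\tau$.
\end{proof}

For the rest of this section, fix a level $\tau_0$ with $h_0:=h(\tau_0)>0$, and
put $\kappa=1.01h_0$. By right continuity there are $\tau_1>\tau_0$ and $C$ such
that
\begin{equation}\label{eqn:crude}
N_n(\tau)\le Ce^{\kappa n}\qquad\text{for all $n\ge0$ and all $\tau\le\tau_1$.}
\end{equation}
We consider only levels $\tau\le\tau_1$.

\subsection{Counting the obstructions}

Let $c$ be a $\tau$-segment of length $n$. A \emph{window} with centre $k$ and
radius $r$ is an interval $[k-r,k+r]\subset[0,n]$, where $k$ and $r\ge3$ are
integers. It is \emph{high} if
\[
b(c(s))>\tau-e^{-r}\qquad\text{for some $s$ with $|s-k|\le\tfrac12$.}
\]
This depends only on the restriction of $c$ to the window.

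\begin{lemma}\label{lem:high}
The number of labels of high windows of radius $r$ is at most
$C\exp(\frac{11}{12}\kappa\cdot2r)$.
\end{lemma}

\begin{proof}
Translate so that the mark $\gamma_k$ is the identity. The label of the window is
then $\alpha^{-1}\beta$, where $\alpha=\gamma_{k-r}$ and $\beta=\gamma_{k+r}$.
There are at most $N_r(\tau)$ possibilities for each of $\alpha$ and $\beta$.

Take $s$ as in the definition, and $H$ with $b(c(s))=b_H(c(s))$. Since
$c(k)\in B$, the horoball $H$ belongs to a fixed finite list, so we may fix it.
The function $f=b_H\circ c$ satisfies $|f'|\le1$ and $f''\ge-1$, and
$f\le f(s)+e^{-r}$ on $[s-1,s+1]$. Therefore $f'(s)^2\le2e^{-r}<1/9$. So
\eqref{eqn:peak} applies with $|s_0-s|<1/2$. In particular $s_0$ lies in the
window, and $\tau-e^{-r}<f(s_0)\le\tau$.

Use $M_H$ as the coordinate system. Then $c$ is part of a semicircle whose top
lies in a fixed compact subset of $X$, and whose endpoints satisfy
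$\bigl||\xi-\eta|-R\bigr|\le Ce^{-r}$, where $R=2e^\tau$. Let $z(\gamma)\in\CC$
be the horizontal coordinate of $\gamma o$. Then $z(\alpha)$ and $z(\beta)$ lie
in a fixed bounded set, within $Ce^{-r}$ of $\xi$ and $\eta$ respectively. Hence
\begin{equation}\label{eqn:unit}
\bigl||z(\alpha)-z(\beta)|-R\bigr|\le Ce^{-r}.
\end{equation}
Let $I$ be the set of pairs $(\alpha,\beta)$ that arise, and put
$r'=r-\lfloor r/3\rfloor$. We need two observations.

First, a disc of radius $O(e^{-r/3})$ contains $z(\beta)$ for at most
$CN_{r'}(\tau)$ of the elements $\beta$ that arise. Indeed, the point
$c(k+\lfloor r/3\rfloor)$ is then within a bounded hyperbolic distance of the
point at height $e^{-r/3}$ above the centre of the disc. So there are boundedly
many possibilities for its mark, and $\beta$ is the product of this mark and a
label of length $r'$. The same holds for $\alpha$.

Second, suppose that $d=|z(\alpha)-z(\alpha')|\ge e^{-r/3}$. Then the points
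$z(\beta)$ for which both $(\alpha,\beta)$ and $(\alpha',\beta)$ belong to $I$
lie in two discs of radius $Ce^{-r/3}$. To see this, place $z(\alpha)$ and
$z(\alpha')$ at $\mp d/2$, and write $z(\beta)=u+iv$. Subtracting the squares of
the two distances and using \eqref{eqn:unit} gives $|2ud|\le Ce^{-r}$, so
$|u|\le Ce^{-2r/3}$. Then $v^2=R^2-d^2/4+O(e^{-2r/3})$, which determines $|v|$ up
to $O(e^{-r/3})$.

Now count the triples $(\alpha,\alpha',\beta)$ with
$(\alpha,\beta),(\alpha',\beta)\in I$. Whether $d<e^{-r/3}$ or $d\ge e^{-r/3}$,
the two observations give at most $CN_r^2N_{r'}$ triples. By the Cauchy--Schwarz
inequality and \eqref{eqn:crude},
\[
(\#I)^2\le N_r\cdot CN_r^2N_{r'}\le Ce^{11\kappa r/3}.\qedhere
\]
\end{proof}

Let $m\ge3$ be an integer, and call a window \emph{bad} if it is high and has
radius at least $m$. Let $\CCC$ be the collection of $\tau$-segments in which all
but at most $2m+2$ of the integer times lie in bad windows.

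\begin{lemma}\label{lem:gap}
If $m$ is large enough, then $\#\CCC_n\le Ce^{0.97h_0n}$ for all $n$ and all
$\tau\le\tau_1$.
\end{lemma}

\begin{proof}
Given a segment of length $n$ in $\CCC$, take a minimal family of bad windows
covering the same integers as all of them. Listed from left to right, its
odd-numbered members are pairwise disjoint, and so are its even-numbered members.
One of these two subfamilies covers at least half of those integers. It has at
most $n/2m$ members, and total length at least $(\frac12-\frac1m)n-2m$.

The number of possible positions of such a subfamily is at most
$C_me^{\eps_mn}$, where $\eps_m\to0$ as $m\to\infty$. Apply
Lemma~\ref{lem:high} to its members and \eqref{eqn:crude} to the gaps between
them. The constants in those two bounds do not depend on $m$, so
\[
\#\CCC_n\le C_m'\,e^{\eps_mn}\,C^{n/m}
\exp\Bigl(\kappa n-\frac{\kappa}{12}\Bigl(\frac12-\frac1m\Bigr)n\Bigr).
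\]
As $m\to\infty$, the exponential rate on the right tends to
$\frac{23}{24}\kappa$, which is less than $0.97h_0$.
\end{proof}

We fix such an $m$. From now on, constants may depend on it.

\subsection{The decomposition}

Let $\GGG$ be the collection of \emph{good} $\tau$-segments, meaning those
$c\colon[0,n]\to X$ for which
\begin{equation}\label{eqn:good}
\tau-b(c(s))\ge e^{-m-\min\{s,n-s\}}\qquad\text{for all $s\in[0,n]$.}
\end{equation}
Good segments have positive margin. In a $\tau$-segment of length $n$, call an
integer $j\in[m,n-m]$ \emph{free} if it lies in no bad window.

\begin{lemma}\label{lem:decomp}
The free times cut every $\tau$-segment into pieces belonging to $\CCC$. The
subsegment between any two distinct free times belongs to $\GGG$. In particular,
every $\tau$-segment has the form $\CCC\GGG\CCC$, where the core may be empty.
\end{lemma}

\begin{proof}
A bad window contains no free time, so it lies in a single piece. Every integer
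in $[m,n-m]$ is either free or lies in a bad window. This proves the first claim.

Let $j<j'$ be free, let $s\in[j,j']$, and let $k$ be an integer nearest to $s$.
The window with centre $k$ and radius $r=\max\{m,\min\{k-j,j'-k\}\}$ lies in
$[j-m,j'+m]\subset[0,n]$. It contains $j$ or $j'$, so it is not high. Hence
$\tau-b(c(s))\ge e^{-r}$. Since $r\le m+\min\{s-j,j'-s\}$, this is
\eqref{eqn:good} for the subsegment.
\end{proof}

\subsection{Gluing good segments}

Let $\rho=c_0e^{-m}$, where $c_0$ is a sufficiently small absolute constant, and
let $n_0=\log(1/\rho)$. Partition the unit vectors based in $B$ into $V$ sets of
diameter at most $\rho$, called \emph{states}. The state of a segment at an
integer time $j$ is the one containing $\gamma_j^{-1}\dot c(j)$. A
\emph{$P$-loop} is a good segment whose state at both ends is $P$. We always
translate a loop so that its first mark is the identity.

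Fix a state $P$. Choose coordinates on $X$ in which some $v_0\in P$ points
downwards at $x_0=(0,1)$. Put $\Delta^+=\{|z|\le1/2\}$ and
$\Delta^-=\{|z|\ge2\}\cup\{\infty\}$. In the next two proofs, the implied
constants are absolute.

\begin{lemma}\label{lem:mobius}
Let $g$ be the label of a $P$-loop of length $n\ge n_0$. On $\Delta^+$ we have
\[
|g(z)|=O(\rho)\qquad\text{and}\qquad\tfrac12e^{-n}\le|g'(z)|\le2e^{-n},
\]
and $gx_0$ is within a bounded distance of $(g(0),e^{-n})$. The same statements
hold for $g^{-1}$ on $\Delta^-$, in the coordinate $1/z$.
\end{lemma}

\begin{proof}
Let $c$ be the loop. There are M\"obius maps $k,k'$ within $O(\rho)$ of the
identity such that $kv_0=\dot c(0)$ and $k'v_0=g^{-1}\dot c(n)$. Then $k^{-1}gk'$
moves $v_0$ a distance $n$ along its own geodesic, so it is a map
$z\mapsto e^{-n+i\theta}z$. Since $e^{-n}\le\rho$, all the claims follow.
\end{proof}

Let $(c_i)_{i\in\ZZ}$ be $P$-loops of lengths at least $n_0$, with labels $g_i$.
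Their \emph{concatenation} is the geodesic $c$ with endpoints
\[
\xi=\lim_{k\to\infty}g_0^{-1}g_{-1}^{-1}\cdots g_{-k}^{-1}(\infty),
\qquad
\eta=\lim_{k\to\infty}g_1g_2\cdots g_k(0).
\]
Define $G_i\in\Gamma$ by $G_0=\mathrm{id}$ and $G_i=G_{i-1}g_i$. The \emph{$i$th
arc} of $c$ is the part between the points of $c$ nearest to $G_{i-1}x_0$ and
$G_ix_0$.

\begin{lemma}\label{lem:glue}
The arcs cover $c$. If $c_i$ has margin $\delta_i$, then the minimum of $\tau-b$
on the $i$th arc lies in $[\delta_i/2,\,3\delta_i/2]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:mobius}, $|\eta|$ and $1/|\xi|$ are $O(\rho)$, so $c$ passes
within $O(\rho)$ of $x_0$, in a direction within $O(\rho)$ of $v_0$. Applying this
to the shifted sequences shows that $c$ passes within $O(\rho)$ of every $G_ix_0$,
in order. Thus the arcs cover $c$, and the endpoints of the $i$th arc are within
$O(\rho)$ of those of $G_{i-1}c_i$.

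Geodesics in $X$ converge exponentially. So, writing $n$ for the length of $c_i$,
the point $G_{i-1}c_i(s)$ is within $O(\rho e^{-\min\{s,n-s\}})$ of a point of the
arc, and every point of the arc is this close to $G_{i-1}c_i(s)$ for some $s$. If
$c_0$ is small, then \eqref{eqn:good} shows that this distance is at most
$\frac12(\tau-b(c_i(s)))$. The result follows because $b$ is $\Gamma$-invariant
and $1$-Lipschitz.
\end{proof}

Let $\GGG(P,\delta)$ be the collection of $P$-loops with margin at least $\delta$.
Consider a set $\WWW$ of labels of members of $\GGG(P,\delta)$, all of the same
length $n\ge n_0$. Call it \emph{separated} if the discs $g(\Delta^+)$,
$g\in\WWW$, are at mutual distance at least $e^{-n}$, and the same holds for the
discs $g^{-1}(\Delta^-)$ in the coordinate $1/z$. Put
\[
s(\WWW)=\frac{\log\#\WWW}{n+\log2}.
\]
Let $\sigma_\tau(P,\delta)$ be the supremum of $s(\WWW)$ over all such non-empty
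separated sets, of all lengths, or $0$ if there are none.

\begin{lemma}\label{lem:loops}
A separated set $\WWW$ with at least two elements is a Schottky family with
exponent $s(\WWW)$. Moreover,
\[
\sigma_\tau(P,\delta)\le D(2e^{\tau-\delta/2})\le h(\tau-\delta/2)
\qquad\text{and}\qquad
\#\GGG(P,\delta)_n\le Ce^{\sigma_\tau(P,\delta)n}.
\]
\end{lemma}

\begin{proof}
Every M\"obius map satisfies $|g(z)-g(z')|^2=|g'(z)g'(z')|\,|z-z'|^2$. Together
with Lemma~\ref{lem:mobius}, this shows that distinct sets
$g_1\cdots g_k(\Delta^+)$ are at distance at least $(e^{-n}/2)^k$. Each has
$\mu^+$-measure $(\#\WWW)^{-k}$. The same applies to $\mu^-$, so $\WWW$ has
exponent $s(\WWW)$. In particular $\dim_HK^+\ge s(\WWW)$. By
Lemma~\ref{lem:glue}, we have $\lag\le2e^{\tau-\delta/2}$ on $K^+$. With
Lemma~\ref{lem:upper}, this gives the bounds on $\sigma_\tau(P,\delta)$.

Let $n\ge n_0$. If two labels $g,\tilde g$ of length $n$ violate the separation
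condition, then Lemma~\ref{lem:mobius} bounds either $d(gx_0,\tilde gx_0)$ or
$d(g^{-1}x_0,\tilde g^{-1}x_0)$. Since $x_0\in B$ and $\Gamma$ is discrete, each
label is in conflict with boundedly many others. So there is a separated set with
$\#\WWW\ge C^{-1}\#\GGG(P,\delta)_n$. As $s(\WWW)\le2$, the last inequality
follows. For $n<n_0$ it is trivial.
\end{proof}

\subsection{Comparing two levels}

Write $\sigma_\tau(\delta)=\max_P\sigma_\tau(P,\delta)$.

\begin{proposition}\label{prop:compare}
Let $\alpha=h_0/(100V)$. There are $C,\delta_0>0$ such that for all
$\tau\le\tau_1$ and $0<\delta<\delta_0$,
\[
h(\tau)\le\max\{0.98h_0,\ \sigma_\tau(\delta)\}+C\delta^\alpha.
\]
\end{proposition}

\begin{proof}
Define $n_1$ by $\delta=e^{-m-n_1}$. Cut a $\tau$-segment at its free times.
Among the pieces that lie between two free times, call those of length at most
$n_1$ \emph{short} and the others \emph{long}. By Lemma~\ref{lem:decomp} and
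\eqref{eqn:good}, short pieces have margin at least $\delta$. Unless it has no
free time, the segment consists of an initial piece, then \emph{runs} of short
pieces separated by single long pieces, and then a final piece. A run may be
empty.

Consider a run. Go from its first free time to the last free time in the run with
the same state $P$. The part traversed is empty or belongs to $\GGG(P,\delta)$, by
Lemma~\ref{lem:decomp}. If the run has not ended, traverse one more piece and
repeat. No state is used twice, so the run is a concatenation of at most $V$ such
loops and at most $V$ members of $\CCC$.

Let $s=\max\{0.98h_0,\sigma_\tau(\delta)\}+\eps$, where $0<\eps\le1$.
Lemmas~\ref{lem:gap} and~\ref{lem:loops} give
\begin{gather*}
S:=1+\sum_n\#\CCC_ne^{-sn}\le C,\qquad
S':=\sum_{n>n_1}\#\CCC_ne^{-sn}\le Ce^{-h_0n_1/100},\\
G:=1+\sum_P\sum_n\#\GGG(P,\delta)_ne^{-sn}\le C/\eps.
\end{gather*}
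Labels multiply under concatenation, so
\[
\sum_n\#\LLL(\tau)_ne^{-sn}\le S+S^2(GS)^V\sum_{k\ge0}\bigl(S'(GS)^V\bigr)^k.
\]
Now $S'(GS)^V\le C\eps^{-V}\delta^{h_0/100}$. This is less than $1$ when
$\eps=C'\delta^\alpha$ for a large enough constant $C'$, and this $\eps$ is at
most $1$ when $\delta$ is small. The series then converges, so $h(\tau)\le s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Take $\tau=\tau_0$ in Proposition~\ref{prop:compare} and let $\delta\to0$. By
Lemma~\ref{lem:loops}, we obtain
\begin{equation}\label{eqn:sigma}
\lim_{\delta\to0}\sigma_{\tau_0}(\delta)=h_0.
\end{equation}
The same lemma then shows that $D(2e^{\tau_0})\ge h_0$, and that $h$ is continuous
from the left at $\tau_0$. With Lemma~\ref{lem:upper}, this gives
$D(2e^{\tau_0})=h(\tau_0)$.

Choose $\tau_2<\tau_0$ with $h(\tau_2)>0.98h_0$. If
$\tau_2\le\tau-\delta/2<\tau\le\tau_1$ and $\delta<\delta_0$, then
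Proposition~\ref{prop:compare} and Lemma~\ref{lem:loops} give
\[
0\le h(\tau)-h(\tau-\delta/2)\le C\delta^\alpha.
\]
So $h$ is H\"older continuous near every level at which it is positive.

At a level $\tau$ where $h$ vanishes, Lemma~\ref{lem:upper} gives
$D(2e^\tau)=0$. There $h$ is continuous because it is non-negative,
non-decreasing and continuous from the right. Since $\tau_*$ was arbitrary, the
proof is complete.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: dimension of the spectra}
\label{sec:spectra}

Let $t=2e^\tau$. By Lemma~\ref{lem:upper} and part (1), it remains to prove that
$\dim_H(\Lag\cap(0,t))\ge\min\{1,2h(\tau)\}$ when $h(\tau)>0$. Let
$\tau_0\le\tau$ be the least level with $h(\tau_0)=h(\tau)$. We use the
constructions of \S\ref{sec:regularity} with this $\tau_0$, and all segments
below are $\tau_0$-segments. Fix $s$ with $0<s<h_0$.

\subsection{One higher excursion}

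As in \cite{Mo}, we combine a large Cantor set with a single excursion that
rises above it.

\begin{lemma}\label{lem:excursion}
There are a state $P$, a number $\delta>0$, a separated set $\WWW$ of labels from
$\GGG(P,\delta)$ with $s(\WWW)>s$, and a $P$-loop of length at least $n_0$ whose
margin $\delta'$ satisfies $0<\delta'<\delta/3$.
\end{lemma}

\begin{proof}
There are finitely many states, so \eqref{eqn:sigma} gives one with
$\sigma_{\tau_0}(P,\delta)\to h_0$ as $\delta\to0$. This provides $\delta$ and
$\WWW$. If every $P$-loop of length at least $n_0$ had margin at least
$\delta/3$, then Lemma~\ref{lem:loops} would bound this limit by
$h(\tau_0-\delta/6)$. That is less than $h_0$, by the choice of $\tau_0$. So some
such loop has a smaller margin, and this margin is positive by \eqref{eqn:good}.
\end{proof}

Let $e$ be the label of this loop. A pair $(\xi,\eta)\in K^-\times K^+$
determines a sequence $(g_i)_{i\in\ZZ}$ with $g_1=e$ and $g_i\in\WWW$ for
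$i\ne1$, whose concatenation $c_{\xi,\eta}$ runs from $\xi$ to $e\eta$. By
Lemma~\ref{lem:glue}, we have $b\le\tau_0-\delta/2$ on every arc except the one
with index $1$. On that arc,
\begin{equation}\label{eqn:top}
\tau_0-\delta/2<\tau_0-3\delta'/2\le\max b\le\tau_0-\delta'/2.
\end{equation}

\begin{lemma}\label{lem:lagrange}
For every $(\xi,\eta)\in K^-\times K^+$, we have
$\mar(c_{\xi,\eta})\in\Lag\cap(0,t)$.
\end{lemma}

\begin{proof}
By \eqref{eqn:top}, this value is less than $t$ and is attained on the arc with
index $1$. Form a new sequence by starting with any past in $\WWW$ and then
writing down the blocks $g_{-k}\cdots g_k$ for $k=1,2,3,\dots$. Let $c$ be its
concatenation. On the arcs of $c$ corresponding to members of $\WWW$, we have
$b\le\tau_0-\delta/2$. Translate the arc corresponding to the $k$th occurrence of
$e$ back to index $1$. By Lemma~\ref{lem:mobius}, the endpoints of the translated
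geodesic converge to $(\xi,e\eta)$, so the translated arcs converge to the arc of
$c_{\xi,\eta}$ with index $1$. Thus the forward endpoint of $c$ has Lagrange value
$\mar(c_{\xi,\eta})$.
\end{proof}

\subsection{Completion of the proof}

The arcs with index $1$ lie in a fixed compact set. So there is a finite set
$\HHH'\subset\HHH$ such that
\[
\mar(c_{\xi,\eta})=\max_{H\in\HHH'}|M_H\xi-M_He\eta|
\qquad\text{for all $(\xi,\eta)\in K^-\times K^+$.}
\]
Each function in this maximum is finite, positive and continuous. The sets on
which they attain the maximum form a finite closed cover of $K^-\times K^+$, so
one of them contains a non-empty relatively open set $U^-\times U^+$. Apply
Proposition~\ref{prop:distance} with the corresponding maps $M^-=M_H$ and
$M^+=M_He$. By Lemma~\ref{lem:lagrange}, we obtain
$\dim_H(\Lag\cap(0,t))\ge\min\{1,2s\}$. Letting $s\to h_0$ proves
Theorem~\ref{thm:main}(2). \qed

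\section{Proof of Proposition~\ref{prop:distance}}\label{sec:technical}

We follow the method of Hochman and Shmerkin \cite{HS}. When we zoom in on a
typical point of $K^-\times K^+$, the two factors are seen with equidistributed
sizes and rotations. A Marstrand-type estimate then applies on average over the
scales.

\subsection{Multipliers}

Conjugate $\WWW$ so that $0\in K^+$ and $\infty\in K^-$. If $K^-\cup K^+$ lies on
a circle, arrange also that this circle is $\RR\cup\{\infty\}$ and put $\FF=\RR$;
the members of $\WWW$ then have real coefficients. Otherwise put $\FF=\CC$.

For $p\in K^-$, let $N_p(z)=z/(1-z/p)$. These maps are uniformly bi-Lipschitz on
$K^+$. For $g\in\WWW$, the map $N_p\circ g$ has its pole at $g^{-1}p$, so
\begin{equation}\label{eqn:cocycle}
N_p\circ g=\mathrm{const}+\lambda(p,g)\,N_{g^{-1}p},
\qquad
\lambda(p,g)=\frac{g'(0)}{(1-g(0)/p)^2}.
\end{equation}
Replacing $\WWW$ by the set of $k$-fold products does not change $K^\pm$ or
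$\mu^\pm$. We may therefore assume that $|\lambda|<1$, and that the same holds
for the family $\WWW^{-1}$ in the coordinate $1/z$.

Let $A\subset\CC^*$ be the closed subgroup generated by the multipliers, at their
attracting fixed points, of all products of members of $\WWW$. The next lemma is
a version of the usual cross-ratio argument for non-arithmeticity; compare
\cite{Da}.

\begin{lemma}\label{lem:group}
If $\FF=\CC$, then $A=\CC^*$. If $\FF=\RR$, then $A$ is $(0,\infty)$ or $\RR^*$.
In every case $\lambda$ takes values in $A$.
\end{lemma}

\begin{proof}
For this proof, use a coordinate in which $K^\pm\subset\CC$. Let $g$ and
$\tilde g$ be products with repelling points $\xi,\xi'$ and attracting points
$\eta,\eta'$. Divide the multiplier of $g^n\tilde g^n$ by those of $g^n$ and
$\tilde g^n$. Computing traces shows that the quotient tends to $R^{-2}$, where
\[
R=\frac{(\eta-\xi')(\eta'-\xi)}{(\eta-\xi)(\eta'-\xi')}.
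\]
Pairs of fixed points are dense in $K^-\times K^+$. Hence $R^2\in A$ for all
$\xi,\xi'\in K^-$ and $\eta,\eta'\in K^+$.

Let $\mathfrak a\subset\CC$ be the Lie algebra of $A$, a real subspace. Fix
$\xi\in K^-$, and let $\xi'\to\xi$ in $K^-$ in such a way that
$(\xi'-\xi)/|\xi'-\xi|$ has a limit $v$. Then $\log R\to0$, so eventually
$\log R\in\mathfrak a$. Dividing by $|\xi'-\xi|$, we find that
\[
v\Bigl(\frac1{\eta'-\xi}-\frac1{\eta-\xi}\Bigr)\in\mathfrak a
\qquad\text{for all $\eta,\eta'\in K^+$.}
\]
Thus $\mathfrak a\ne0$. If $\mathfrak a$ is a line, then $K^+$ lies on a circle
through $\xi$. This circle does not depend on $\xi$, because $K^+$ is infinite, so
$\FF=\RR$. Consequently $A=\CC^*$ when $\FF=\CC$.

When $\FF=\RR$, the multipliers are real, so $(0,\infty)\subset A\subset\RR^*$. If
$A=(0,\infty)$, then each $g\in\WWW$ preserves the orientation of the real line,
and $\lambda>0$.
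\end{proof}

\subsection{A scaling flow}

Let $\Omega=\WWW^\ZZ$, with the shift $\theta$ and the uniform Bernoulli measure.
Put
\[
p(\omega)=\lim_{k\to\infty}\omega_0^{-1}\omega_{-1}^{-1}\cdots\omega_{-k}^{-1}(\infty),
\qquad
\lambda(\omega)=\lambda(p(\omega),\omega_1),
\]
and $\lambda_k(\omega)=\prod_{j<k}\lambda(\theta^j\omega)$. The function $\lambda$
is H\"older continuous, and \eqref{eqn:cocycle} gives
\begin{equation}\label{eqn:zoom}
N_{p(\omega)}\circ\omega_1\cdots\omega_k
=\mathrm{const}+\lambda_k(\omega)N_{p(\theta^k\omega)}.
\end{equation}
If $\theta^k\omega=\omega$, this shows that $\lambda_k(\omega)$ is the multiplier
of $\omega_1\cdots\omega_k$.

Let $Z$ be the quotient of $\Omega\times A$ by the relation
$(\omega,a)\sim(\theta\omega,a\lambda(\omega))$. We identify it with the
fundamental domain $\{|\lambda(\theta^{-1}\omega)|<|a|\le1\}$, whose definition
involves only $a$ and the \emph{past} $(\omega_j)_{j\le0}$. The product of the
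Bernoulli and Haar measures induces a probability measure on $Z$. This measure is
invariant under the action of $A$, and in particular under the flow
$(\omega,a)\mapsto(\omega,e^ua)$, $u\in\RR$.

\begin{lemma}\label{lem:wm}
This flow is weakly mixing.
\end{lemma}

\begin{proof}
Decompose an eigenfunction under the compact group $\{a\in A:|a|=1\}$. Each
non-zero component has the form $\chi(a)f(\omega)$, where $\chi$ is a unitary
character of $A$, the function $f$ is measurable, and
$f(\theta\omega)\chi(\lambda(\omega))=f(\omega)$ almost everywhere. By ergodicity
we may assume that $|f|=1$.

By Liv\v{s}ic's regularity theorem \cite{Li,PP}, a measurable circle-valued
solution of such an equation, with a H\"older cocycle over a Bernoulli shift,
agrees almost everywhere with a continuous solution. Evaluating along periodic
orbits shows that $\chi=1$ on all multipliers. So $\chi$ is trivial, and $f$ is
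constant.
\end{proof}

\subsection{Local entropy averages}

The following is a form of the local entropy averages lemma of \cite{HS}. We
include a proof. By the \emph{entropy at scale $r$} of a real random variable, we
mean its Shannon entropy for the partition into intervals $[kr,(k+1)r)$. This
changes by $O(1)$ if the variable is translated, or perturbed by $O(r)$.

\begin{lemma}\label{lem:lea}
Let $T\ge1$, and let $\FFF_0\subset\FFF_1\subset\cdots$ be finite
$\sigma$-algebras on a probability space. Let $Y$ be a real random variable that
varies by at most $C_1e^{-jT}$ on each atom of $\FFF_j$. Let $H_j$ be the entropy
of $Y$ at scale $e^{-(j+1)T}$, conditioned on the atom of $\FFF_j$. Suppose that
\[
\varliminf_{n\to\infty}\frac1n\sum_{j<n}H_j\ge\beta T\quad\text{almost surely.}
\]
Then the set of values of $Y$ has Hausdorff dimension at least $\beta-C/T$, where
$C$ depends only on $C_1$.
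\end{lemma}

\begin{proof}
Choose a point in each atom of $\FFF_j$, and let $J_j$ be the partition interval
of length $e^{-jT}$ containing the value of $Y$ at that point. Let $p_j$ be the
conditional probability, given $\FFF_j$, of the observed value of $J_{j+1}$. Then
$\mathbb{E}(-\log p_j\mid\FFF_j)\ge H_j-C$. On each atom of $\FFF_j$, the variable
$J_{j+1}$ takes at most $Ce^T$ values, so the $\log p_j$ have bounded second
moments. By the strong law for martingale differences,
$\prod_{j<n}p_j\le e^{-n(\beta T-C)}$ for all large $n$, almost surely.

Let $q_n$ be the unconditional probability of the observed sequence
$(J_1,\dots,J_n)$. Then $q_n/\prod_{j<n}p_j$ is a non-negative supermartingale, so
it is almost surely bounded. Hence there are $n'$ and an event $E$ of positive
probability on which $q_n\le e^{-n(\beta T-C)}$ for all $n\ge n'$.

If $|Y-x|\le e^{-nT}$, then $J_j$ lies within $Ce^{-jT}$ of $x$ for each $j\le n$.
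This leaves at most $C^n$ sequences $(J_1,\dots,J_n)$. Therefore
\[
\PP\bigl(E\cap\{|Y-x|\le e^{-nT}\}\bigr)\le C^ne^{-n(\beta T-C)}
\]
for all $x$ and all $n\ge n'$. The mass distribution principle completes the
proof.
\end{proof}

\subsection{Completion of the proof}

We apply the above to two Schottky families: $\WWW^{-1}$ in the coordinate $1/z$,
with index $1$, and $\WWW$, with index $2$. They have the same group $A$. Write
$K_i\subset\FF$ for their attractors, $\mu_i$ for the measures on these, and $Z_i$
for their scaling flows. Regard $F=|M^-\xi-M^+\eta|$ as a function of
$(1/\xi,\eta)\in\FF^2$.

Both partial gradients of $F$ are non-zero at some point of $U^-\times U^+$. For
$\FF=\CC$ this holds at every point, by conformality. For $\FF=\RR$, note that the
distance from a point to the points of a circle or line has at most two critical
points, unless the point is the centre. So each partial derivative is non-zero on
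an open dense subset of $U^-\times U^+$. After composing $M^\pm$ with suitable
products from the two families, we may assume that $F$ is smooth near
$K_1\times K_2$, that both partial gradients are non-zero there, and that
$U^\pm=K^\pm$.

Fix $0<\beta<\min\{1,2s\}$. Let $w=(w_1,w_2)\in(\FF^*)^2$, let $T\in\NN$, and let
$\zeta=((\omega^1,a_1),(\omega^2,a_2))\in Z_1\times Z_2$. Define
$\Theta_{T,w}(\zeta)$ to be the entropy at scale $e^{-T}$ of
\[
W=\re\sum_{i=1}^2w_ia_iN_{p(\omega^i)}(y_i),
\]
where the $y_i$ are independent with laws $\mu_i$. This is a bounded measurable
function of $\zeta$.

\begin{lemma}\label{lem:marstrand}
We have $\int\Theta_{T,w}\,d\zeta\ge\beta T-C$, where $C$ does not depend on $T$
and is uniform for $w$ in compact subsets of $(\FF^*)^2$.
\end{lemma}

\begin{proof}
This is Kaufman's energy argument \cite{Ka}. Let $W'$ be an independent copy of
$W$ for the same $\zeta$, formed from $y'=(y_1',y_2')$. Entropy is at least minus
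the logarithm of the collision probability, so
\[
\Theta_{T,w}(\zeta)\ge-\log\PP(|W-W'|\le e^{-T})
\ge\beta T-\log\mathbb{E}|W-W'|^{-\beta}.
\]
For fixed $\omega^i$, $y$ and $y'$, the difference $W-W'$ is a real linear function
of $(a_1,a_2)\in\FF^2$ whose norm is comparable to $|y-y'|$. The measure on $Z_i$
has bounded density with respect to the product of the Bernoulli measure and
Lebesgue measure on the unit ball of $\FF$. Since $\beta<1$, it follows that
\[
\int\mathbb{E}|W-W'|^{-\beta}\,d\zeta\le C\,\mathbb{E}|y-y'|^{-\beta}.
\]
The right side is finite, because $\mu_1\times\mu_2$ gives mass $O(r^{2s})$ to
balls of radius $r$ and $\beta<2s$. Now apply Jensen's inequality.
\end{proof}

By Lemma~\ref{lem:wm}, every time-$T$ map of the product flow on $Z_1\times Z_2$
is ergodic. Fix a countable dense set of vectors $w$. By Fubini's theorem, we can
fix the pasts of $\omega^1,\omega^2$ and the numbers $a_1,a_2$ with the following
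property. For almost every pair of futures, every $T\in\NN$ and every $w$ in this
set, the time-$T$ averages of $\Theta_{T,w}$ along the orbit of $\zeta$ converge
to its integral. The futures remain independent Bernoulli sequences, and they form
our probability space.

Let $x_i=\lim_k\omega^i_1\cdots\omega^i_k(0)\in K_i$, and let $Y=F(x_1,x_2)$. Use
$X_i=a_iN_{p(\omega^i)}(x_i)$ as new coordinates; these are fixed M\"obius
functions of $x_i$. In these coordinates the gradient of $F$ on $K_1\times K_2$
takes values in a compact subset of $(\FF^*)^2$, where $w$ is identified with the
functional $X\mapsto\re(w_1X_1+w_2X_2)$.

Fix $T$. Let $k_i(j)$ be the first $k\ge0$ with
$|e^{jT}a_i\lambda_k(\omega^i)|\le1$. This is a bounded stopping time. Let
$\FFF_j$ be generated by the two futures up to these times. Let
$\zeta_j=((\omega^{1,j},a_{1,j}),(\omega^{2,j},a_{2,j}))$ be the image of $\zeta$
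under the flow at time $jT$. Its pasts and the numbers $a_{i,j}$ are
$\FFF_j$-measurable. By \eqref{eqn:zoom}, on each atom of $\FFF_j$,
\[
X_i=\mathrm{const}+e^{-jT}a_{i,j}N_{p(\omega^{i,j})}(y_i),
\]
where the $y_i$ are conditionally independent with laws $\mu_i$. In particular,
$Y$ varies by at most $C_1e^{-jT}$ on the atom, and $C_1$ does not depend on $T$.

Given the futures, choose $w$ in our countable set within $e^{-T}$ of the gradient
of $F$ at $(X_1,X_2)$. For all large $j$, the function $F$ differs on the atom of
$\FFF_j$ from a constant plus $\re(w_1X_1+w_2X_2)$ by at most $Ce^{-(j+1)T}$. Thus,
in the notation of Lemma~\ref{lem:lea}, $H_j\ge\Theta_{T,w}(\zeta_j)-C$, with $C$
independent of $T$. Lemma~\ref{lem:marstrand} and the choice of the pasts give
\[
\varliminf_{n\to\infty}\frac1n\sum_{j<n}H_j\ge\beta T-C\quad\text{almost surely.}
\]
By Lemma~\ref{lem:lea}, $\dim_HF(K_1\times K_2)\ge\beta-C/T$. Letting
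$T\to\infty$, and then $\beta\to\min\{1,2s\}$, proves
Proposition~\ref{prop:distance}. \qed

\end{document}
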